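# The quintic nonlinear Schrödinger equation on cones and asymptotically conic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing energy-critical NLS on three-dimensional spaces with conic geometry. On every metric cone over a closed surface, all finite-energy solutions are shown to be global and to scatter. On asymptotically conic manifolds we prove large-data global well-posedness, provided a lossless Strichartz estimate holds and almost every geodesic from each point escapes. This covers all nontrapping manifolds and some that trap. On these manifolds, scattering holds in any range of energies on which a virial functional is positive.

## 1. Introduction

We study large solutions of
$$(i\partial_t+\Delta)u=|u|^4u,\qquad u(0)=u_0\in\dot H^1(Z),\tag{NLS}$$
where $(Z,g)$ is a three-dimensional Riemannian manifold of one of two kinds.

- A *cone* $C(Y)=(0,\infty)\times Y$ with $g=dr^2+r^2\gamma$, where $(Y,\gamma)$ is a smooth closed surface. The tip is not a point of $Z$.
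- An *asymptotically conic manifold* $M$. It is complete and connected, and outside a compact set it is $(R_0,\infty)\times Y$ with $g=dr^2+r^2\gamma(1/r)$. Here $\gamma(\cdot)$ is a smooth family of metrics on $[0,1/R_0]$, and $Y$ may be disconnected. We extend $r$ to a smooth function $r\ge1$ on $M$.

The operator $\Delta$ is the Friedrichs extension, and $\dot H^1(Z)$ is the completion of $C_c^\infty(Z)$ under $\|\nabla f\|_2$. Solutions belong to $C_t\dot H^1\cap L^4_{t,\mathrm{loc}}L^\infty_x$ and satisfy the Duhamel formula. They conserve
$$E(u)=\int_Z\tfrac12|\nabla u|^2+\tfrac16|u|^6 .$$
A solution *scatters* if $e^{-it\Delta}u(t)$ converges in $\dot H^1$ as $t\to\pm\infty$.

On $\mathbb R^3$, global existence and scattering were proved by Bourgain [5] for radial data and by Colliander, Keel, Staffilani, Takaoka and Tao [7] in general. Analogues hold on hyperbolic spaces [11, 17], outside a strictly convex obstacle [15], and with an inverse-square potential [14].

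The closest earlier result is due to Jao [12], who treated nontrapping metrics on $\mathbb R^3$ that are Euclidean outside a ball. He proved global well-posedness, and scattering when the perturbation is small in $C^3$. On cones and conic ends, global Strichartz estimates are known [4, 10, 18], but we are not aware of a large-data energy-critical theory. There the geometry persists at all large scales, a cone diffracts at its tip, and conjugate points can destroy the dispersive estimate.

Our first result makes no assumption on the curvature, topology or geodesic flow of $Y$.

**Theorem 1.1.** *Let $Z=C(Y)$. For every $u_0\in\dot H^1(Z)$, (NLS) has a unique global solution. It scatters and obeys*
$$\|u\|_{L^4_tL^\infty_x(\mathbb R\times Z)}+\|u\|_{L^{10}_{t,x}(\mathbb R\times Z)}\le C(Z,E(u_0)).\tag{1.1}$$

On $M$ we impose two hypotheses.

- **(H1)** $\|e^{it\Delta}f\|_{L^3_tL^{18/5}_x(\mathbb R\times M)}\lesssim\|f\|_2$.
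- **(H2)** For every $x\in M$ and almost every unit vector $\omega\in T_xM$, we have $r(\exp_x\sigma\omega)\to\infty$ as $\sigma\to\infty$.

Both hold if $M$ is nontrapping; see Lemma 2.1. A *virial field* is a smooth real vector field $X$ with $|X|\lesssim r$, $|\nabla X|\lesssim1$ and $\nabla\operatorname{div}X\in L^3$. Its virial functional is
$$V_X(f)=\int_Z2\operatorname{Re}\langle\nabla_{\nabla f}X,\nabla\bar f\rangle+\tfrac12\langle\nabla\operatorname{div}X,\nabla|f|^2\rangle+\tfrac23(\operatorname{div}X)|f|^6 .$$

**Theorem 1.2.** *Let $M$ satisfy (H1) and (H2), and let $E_0>0$.*

*(i) Every $u_0\in\dot H^1(M)$ yields a unique global solution, and $\|u\|^4_{L^4_tL^\infty_x(J\times M)}\le C(M,E(u_0))(1+|J|)$ for every interval $J$.*

*(ii) The norms in (1.1) are uniformly bounded over all solutions with $E\le E_0$ if and only if no nonzero solution with $E\le E_0$ has precompact orbit in $\dot H^1(M)$.*

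*(iii) Suppose some virial field satisfies $V_X(f)>0$ whenever $0<E(f)\le E_0$. Then all solutions with $E\le E_0$ obey (1.1) and scatter.*

Part (iii) applies at all energies to metrics far from the Euclidean one, including one with a closed geodesic.

**Corollary 1.3.** *All finite-energy solutions obey (1.1) and scatter on the following manifolds.*

*(a) $\mathbb R^3$ with a smooth metric $d\rho^2+f(\rho)^2g_{S^2}$, where $f'>0$, $\log f$ is concave, and $f$ is affine for large $\rho$. The same holds for sufficiently $C^2$-small smooth perturbations supported in a fixed compact set.*

*(b) $\mathbb R^2\times S^1$ with metric $d\rho^2+a(\rho)^2d\theta^2+b(\rho)^2dz^2$. Here $(a,b)=(\sinh\rho,\cosh\rho)$ for $\rho\le1$, $a',b'>0$ for $\rho>0$, and $\log(ab)$ is concave. For large $\rho$, both $a$ and $b$ are constant multiples of $\rho+c$.*

We do not prove scattering on every nontrapping manifold. Part (ii) identifies the only possible obstruction.

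Our strategy is that of Ardila and Murphy [1] for the cubic-quintic equation with inverse-square potential, which builds on [14, 15]. When scaling and translation are both broken, each escaping regime has its own limiting equation, whose solutions can be embedded in the original problem. The remaining minimal solution is then excluded wherever the virial functional is positive. For a profile of width $\lambda_n$ centered at $x_n$, we meet three regimes:

- If $r(x_n)/\lambda_n\to\infty$, the model is the equation on $\mathbb R^3$, and we use [7].
- If $\lambda_n\to\infty$ and $r(x_n)\lesssim\lambda_n$, the model is the equation on the cone at infinity, and we use Theorem 1.1.
- If $\lambda_n\sim1$ and $x_n$ is bounded, the profile lives on $M$ and is treated by the virial argument.

Embedding requires that a concentrated linear wave never refocus. We prove more: at late times it carries vanishing energy in every ball that is small compared with the distance traveled (Proposition 3.3). While that distance is $O(r(x_n))$, we follow the geodesic flow, as Jao does. Afterwards we combine the pseudoconformal identity [9] with the continuity of the spectral measure. This needs no description of the wave at the tip.

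Proposition 3.3 also lets us compare nonlinear solutions through their weak limits, in the spirit of [2]. As in [5], we split off a single bubble, so no profile decomposition or local smoothing estimate is used. Lafontaine and Laurent [16] study related reconcentration questions for the wave equation outside weakly trapping obstacles.

The paper has four further sections.

- Section 2 contains the linear estimates, the local theory and the virial identity.
- Section 3 describes the limiting geometries and proves that concentrated waves disperse.
- Section 4 proves Theorem 1.2(i) and constructs minimal blowup solutions.
- Section 5 rules these solutions out.

## 2. Preliminaries

Implicit constants may depend on $Z$ and on a bound for the energy. We write $F(u)=|u|^4u$ and $S_J(u)=\|u\|_{L^4_tL^\infty_x(J\times Z)}$. Since $\|u\|_{L^{10}_{t,x}}^{10}\le S_J(u)^4\|u\|^6_{L^\infty_tL^6_x}$, it suffices to bound $S_J$. A cone over a disconnected surface is treated one component at a time.

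We use the standard bounds
$$|B(y,\rho)|\sim\rho^3,\qquad\|f\|_6\lesssim\|\nabla f\|_2,\qquad 0\le e^{s\Delta}(x,y)\lesssim s^{-3/2}e^{-d(x,y)^2/Cs}.\tag{2.1}$$
The third follows from the second [8]. Cutting off at infinity and at the tip, with gradients bounded in $L^3$, shows that $\dot H^1=\{f\in L^6:\nabla f\in L^2\}$.

On $M$ we have $|\nabla r|=1$ for large $r$, and
$$|\operatorname{Hess}(r^2/2)-g|\lesssim r^{-1},\qquad|\nabla\Delta(r^2)|\lesssim r^{-2}.\tag{2.2}$$
On a cone both left sides vanish. Integration by parts against a Lipschitz cutoff gives
$$\|\nabla f\|^2_{L^2(B(y,\rho))}\lesssim\|f\|_{L^2(B(y,2\rho))}\big(\|\Delta f\|_2+\rho^{-1}\|\nabla f\|_2\big).\tag{2.3}$$

**Lemma 2.1 (Strichartz estimates).** *The estimate (H1) holds:*

*(i) on every cone [18];*

*(ii) on every nontrapping $M$ [10];*

*(iii) on $M$ under the trapping hypotheses of [6], by [4]. These require that the trapped geodesics lie in an open set isometric to a geodesically convex subset of a complete manifold with curvature at most a negative constant, and that the topological pressure at $1/2$ be negative.*

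Item (iii) is needed only for Corollary 1.3(b). From now on $Z$ is a cone or satisfies (H1) and (H2). Because (H1) is global in time, $\Delta$ has no eigenvalues.

Define
$$\|f\|_*=\sup_{y,\rho}\rho^{-5/2}\int_{B(y,\rho)}|f|\lesssim\|f\|_6,\qquad\|w\|_{W(J)}=\|\nabla w\|_{L^\infty_tL^2_x}+\|\nabla(i\partial_t+\Delta)w\|_{L^1_tL^2_x}.$$
For $N\in2^{\mathbb Z}$ let
$$P_N=e^{\Delta/N^2}-e^{4\Delta/N^2}=e^{\Delta/2N^2}Q_N,\qquad Q_N=e^{\Delta/2N^2}-e^{7\Delta/2N^2}.$$
The spectral theorem gives $\sum P_Nf=f$ in $\dot H^1$, $\sum N^2\|Q_Nf\|_2^2\lesssim\|\nabla f\|_2^2$ and $\|Q_Nf\|_2\lesssim N^{-2}\|\Delta f\|_2$. By (2.1),
$$\|P_Nf\|_\infty\lesssim\min\{N^{1/2}\|f\|_*,\,N^{-1/2}\|\Delta f\|_2\},\qquad\text{so}\quad\|f\|_\infty^2\lesssim\|\nabla f\|_2\|\Delta f\|_2.\tag{2.4}$$

**Lemma 2.2 (Refined Strichartz).** *We have*
$$S_J(w)^4\lesssim\|w\|_{W(J)}^3\sup_{t\in J}\|w(t)\|_*\lesssim\|w\|^4_{W(J)}.\tag{2.5}$$
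*Moreover, for any $k\in L^\infty_tL^2_x$ and measurable $\rho:J\to(0,\infty)$,*
$$\big\||w|^4k\big\|_{L^1_tL^2_x}\lesssim\|w\|_{W(J)}^4\Big(\|k\|_{L^\infty_tL^2_x}\int_J\frac{dt}{\rho(t)^2}+\sup_{t,y}\|k(t)\|_{L^2(B(y,\rho(t)))}\Big).\tag{2.6}$$

*Proof.* By (2.1), $e^{\Delta/2N^2}$ maps $L^{18/5}$ to $L^\infty$ with norm $O(N^{5/6})$. Thus (H1), the Duhamel formula and Minkowski's inequality give
$$\|P_Nw\|_{L^3_tL^\infty_x}\le N^{-1/6}c_N,\qquad\|c\|_{\ell^2}\lesssim\|w\|_{W(J)}.$$
Let $|w_N|\le|P_Nw|$ and $p\in\{2,\infty\}$. Expand the fourth power and place the three highest frequencies in $L^3_tL^\infty_x$. Since
$$\sum_{N_1\le\dots\le N_4}N_1^{1/2}\prod_{i=2}^4N_i^{-1/6}c_{N_i}\lesssim\|c\|_{\ell^3}^3,$$
we obtain
$$\Big\|\Big(\sum|w_N|\Big)^4k\Big\|_{L^1_tL^p_x}\lesssim\|w\|^3_{W(J)}\sup_NN^{-1/2}\|w_Nk\|_{L^\infty_tL^p_x}.$$
Taking $w_N=P_Nw$, $k=1$ and $p=\infty$ proves (2.5).

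For (2.6), the frequencies $N\le1/\rho(t)$ sum to $O(\rho(t)^{-1/2}\|\nabla w\|_2)$ in $L^\infty_x$. This gives the first term. For the others take $w_N=1_{N>1/\rho(t)}P_Nw$ and $p=2$. Jensen's inequality and (2.1) yield
$$\|kP_Nw\|_2^2\le\|Q_Nw\|_2^2\,\big\|e^{\Delta/2N^2}|k|^2\big\|_\infty\lesssim N\|\nabla w\|_2^2\sup_y\|k\|^2_{L^2(B(y,1/N))},$$
which gives the second term. ∎

### 2.1. Local theory

As in [3], the local theory rests on (2.5) and the chain rule bound
$$\|\nabla(F(u)-F(v))\|_{L^1_tL^2_x}\lesssim\Sigma^4\|\nabla(u-v)\|_{L^\infty_tL^2_x}+\Sigma^3S_J(u-v)\|\nabla v\|_{L^\infty_tL^2_x},$$
where $\Sigma=S_J(u)+S_J(v)$.

A solution on an interval $J$ with $S_J(u)<\infty$ can be continued to $\mathbb R$ by the linear flow. It then has finite $W(\mathbb R)$ norm and solves
$$(i\partial_t+\Delta)u=1_J(t)F(u).\tag{2.7}$$
We allow $J$ to be empty. Contraction mapping, together with subdivision into intervals of small $S$ norm, gives the following.

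**Lemma 2.3.** *(i) If $\|\nabla u_0\|_2\le A$, $0\in J$ and $S_J(e^{it\Delta}u_0)\le\eta\le\eta_0(A)$, then the solution exists on $J$ with $S_J(u)\le2\eta$.*

*(ii) Solutions are unique and conserve energy. If $S(u)$ is finite up to an endpoint of the maximal interval, then that endpoint is infinite and $u$ scatters there.*

*(iii) If $u$ solves (2.7) and $\|u\|_{W(\mathbb R)}<\infty$, then $e^{-it\Delta}u(t)$ is continuous from $[-\infty,\infty]$ to $\dot H^1$. Its value at any one point determines $u$.*

By (2.5), solutions of bounded energy satisfy
$$S_J(u)=1\quad\Longrightarrow\quad\sup_{t\in J}\|u(t)\|_*\gtrsim1.\tag{2.8}$$

### 2.2. The virial identity

Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $\chi_R=\chi(r/R)$ and $m_X(f)=\operatorname{Im}\int\bar f\,Xf$.

**Lemma 2.4.** *Let $X$ be a virial field. Solutions of (NLS) satisfy $\frac d{dt}m_{\chi_RX}(u)=V_{\chi_RX}(u)$. For $f$ in a bounded subset of $\dot H^1$,*
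$$|m_{\chi_RX}(f)|\lesssim R^2,\qquad|V_{\chi_RX}(f)-V_X(f)|\lesssim\|\nabla f\|_{L^2(r>R)}+\|f\|_{L^6(r>R)}.\tag{2.9}$$
*Linear solutions with $u(0)\in H^1$ and $ru(0)\in L^2$ satisfy the identity for $X$ itself, without the sextic term.*

*Proof.* Suppose first that $X$ is compactly supported and $(i\partial_t+\Delta)u=G\in L^1_t\dot H^1$. The usual computation gives the quadratic part of $V_X(u)$ plus $\operatorname{Re}\int(\bar GXu-\bar uXG)$. It is justified by spectrally truncating $u$ and $G$. For $G=F(u)$ the extra term equals $\frac23\int(\operatorname{div}X)|u|^6$.

The bounds (2.9) follow from Hölder's inequality, since $\nabla\operatorname{div}(\chi_RX)$ is bounded in $L^3$. The same estimates on $\{r<2\varepsilon\}$ remove a cutoff at the tip by dominated convergence. For linear solutions, $\|ru(t)\|_2\le\|ru(0)\|_2+C|t|\|\nabla u\|_2$, so we may let $R\to\infty$. ∎

## 3. Concentrated linear waves

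### 3.1. Frames and weak limits

A *frame* is a sequence $(\lambda_n,x_n)\in(0,\infty)\times Z$ in one of the following scenarios. Every sequence has a subsequence that is a frame.

- **Euclidean:** $r(x_n)/\lambda_n\to\infty$. We set $Z_\infty=\mathbb R^3$ and $\Phi_n(y)=\exp_{x_n}(\lambda_ny)$, using an orthonormal basis at $x_n$.
- **Conic:** $r(x_n)\lesssim\lambda_n$, and either $Z$ is a cone or $\lambda_n\to\infty$. We set $Z_\infty=C(Y)$, with link metric $\gamma(0)$ if $Z=M$, and $\Phi_n(r,\theta)=(\lambda_nr,\theta)$.
- **Compact:** $Z=M$, $\lambda_n\to\lambda\in(0,\infty)$, and $x_n$ is bounded. We set $Z_\infty=(M,\lambda^{-2}g)$ and $\Phi_n=\mathrm{id}$.

In each case $\Phi_n$ embeds any compact subset of $Z_\infty$ for large $n$, and $\lambda_n^{-2}\Phi_n^*g$ converges in $C^\infty_{\rm loc}$ to the metric of $Z_\infty$. Section 2 applies on $Z_\infty$. For $\psi\in C_c^\infty(Z_\infty)$, set $\iota_n\psi=\lambda_n^{-1/2}\psi\circ\Phi_n^{-1}$.

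Let $f_n$ be bounded in $\dot H^1(Z)$. We write $f_n\rightharpoonup f$ in the frame if $\lambda_n^{1/2}f_n\circ\Phi_n\to f$ in $L^2_{\rm loc}(Z_\infty)$. The convergence is *strong* if also $\|\nabla f_n\|_2\to\|\nabla f\|_2$.

**Lemma 3.1.** *(i) Some subsequence has a weak limit $f\in\dot H^1(Z_\infty)$, and then $\langle\nabla f_n,\nabla\iota_n\psi\rangle\to\langle\nabla f,\nabla\psi\rangle$.*

*(ii) We have $f_n\rightharpoonup0$ if and only if $\lambda_n^{-5/2}\int_{B(x_n,R\lambda_n)}|f_n|\to0$ for every $R$. Hence $\|f_n\|_*\to0$ if and only if no subsequence has a nonzero weak limit in any frame.*

*(iii) Every $f\in\dot H^1(Z_\infty)$ is the strong limit of some sequence $\phi_n$. For any such sequence, $\|\nabla(\phi_n-\iota_n\psi)\|_2\to\|\nabla(f-\psi)\|_2$. If also $f_n\rightharpoonup f$, then*
$$E(\phi_n)\to E(f),\qquad E(f_n)=E(f)+E(f_n-\phi_n)+o(1).\tag{3.1}$$

*(iv) Suppose $\phi_n$ converges strongly in one frame and has a nonzero weak limit in a second. Then any sequence converging weakly to zero in the first frame also does so in the second.*

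*Proof.* Part (i) is Rellich's theorem.

For (ii), each $B(x_n,R\lambda_n)$ lies in the image under $\Phi_n$ of a fixed compact set, apart from a set of volume $\varepsilon\lambda_n^3$. The $L^6$ bound controls the exceptional set. Conversely, each such image lies in one of these balls.

In (iii), existence follows from a diagonal argument, and the first limit from expanding the square. Local $L^5$ convergence gives
$$\int|f_n|^6-|f_n-\iota_n\psi|^6\to\int|f|^6-|f-\psi|^6.$$
Letting $\psi\to f$ gives the splitting of the sextic term. The quadratic term splits by (i).

For (iv), note that $|\iota_n\psi|\lesssim\lambda_n^{-1/2}1_{B(x_n,C\lambda_n)}$. By (ii) and (iii), a nonzero limit in a frame $(\lambda_n',x_n')$ forces $\lambda_n'\sim\lambda_n$ and $d(x_n,x_n')\lesssim\lambda_n$. Now apply (ii). ∎

**Lemma 3.2.** *Let $u_n$ solve (2.7) with intervals $J_n$ and be bounded in $W(\mathbb R)$. Fix times $t_n$ and a frame. Along a subsequence, $1_{J_n}(t_n+\lambda_n^2s)\to1_J(s)$ almost everywhere for some interval $J$, and*
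$$u_n(t_n+\lambda_n^2s_n)\rightharpoonup v(s)\quad\text{whenever }s_n\to s.$$
*Here $v$ solves (2.7) on $Z_\infty$ with interval $J$ and has finite $W(\mathbb R)$ norm.*

*Proof.* The rescaled solutions are bounded in $L^\infty_tH^1_{\rm loc}$, with time derivatives bounded in $L^\infty_tH^{-1}_{\rm loc}$. So a subsequence converges in $L^5_{\rm loc}$, locally uniformly in time. The limit lies in $L^\infty_t\dot H^1\cap L^4_tL^\infty_x$ by Fatou's lemma, and it solves (2.7) in distributions.

Test functions are dense in $\dot H^1$, so the equation holds in $\dot H^{-1}$. Since $F(v)\in L^1_t\dot H^1$, the Duhamel formula follows. ∎

Taking $J_n$ empty, we see that $f_n\rightharpoonup f$ and $s_n\to s$ imply $e^{i\lambda_n^2s_n\Delta}f_n\rightharpoonup e^{is\Delta}f$. Strong convergence is preserved too, by unitarity.

### 3.2. Dispersion

**Proposition 3.3.** *Let $\phi_n$ converge strongly in a frame $(\lambda_n,x_n)$. Suppose $|t_n|/\lambda_n^2\to\infty$ and $\rho_n=o(|t_n|/\lambda_n)$. Then*
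$$\|e^{it_n\Delta}\phi_n\|_*+\sup_y\|\nabla e^{it_n\Delta}\phi_n\|_{L^2(B(y,\rho_n))}\to0.$$

By Lemma 3.1(iii) and time reversal, we may assume $\phi_n=\iota_n\psi$ and $t_n>0$. We may also pass to subsequences freely. Let $u_n(t)=e^{it\Delta}\iota_n\psi$. Uniformly in $t$,
$$\lambda_n^{-1}\|u_n\|_2\to\|\psi\|_2,\quad\|\nabla u_n\|_2\to\|\nabla\psi\|_2,\quad\|\Delta u_n\|_2\lesssim\lambda_n^{-1},\quad\|u_n\|_\infty\lesssim\lambda_n^{-1/2}.\tag{3.2}$$

We need two lemmas. For the first, suppose $\lambda_n\ll\ell_n\lesssim r(x_n)$, so that the original frame is Euclidean. Along a subsequence independent of $\psi$, the pair $(\ell_n,x_n)$ is a frame, with limit $Z'$ and maps $\Phi_n'$. We may also assume that the points $(\Phi_n')^{-1}(x_n)$ converge to some $x'\in Z'$, along with the chosen orthonormal bases. Put
$$h_n=\lambda_n/\ell_n,\qquad w_n(s)=\lambda_n^{-1}\ell_n^{3/2}\,u_n(\lambda_n\ell_ns)\circ\Phi_n'.$$
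Let $\mathcal G_s$ be the Hamiltonian flow of $|\xi|^2$ on $T^*Z'$. Let $\mu_0=\delta_{x'}\otimes|\hat\psi(\xi)|^2d\xi$, with the unitary Fourier transform.

**Lemma 3.4.** *For each $s\ge0$, the semiclassical measure of $w_n(s)$ at scale $h_n$ is $\mu_s=(\mathcal G_s)_*\mu_0$. It has full mass $\|\psi\|_2^2$, so no mass escapes from the compact subsets of $Z'$.*

*Proof.* We use the standard calculus [19]. The measure at $s=0$ is $\mu_0$, and $ih_n\partial_sw_n+h_n^2\Delta_nw_n=0$, where $\Delta_n$ is the Laplacian of the rescaled metric.

Let $O$ be the open set of phase points whose trajectories stay in $Z'$ during $[0,s]$. On a cone, only inward radial trajectories reach the tip. Thus $\mu_0$ is carried by $O$ in every case.

For $a\in C_c^\infty(O)$, the symbols $a\circ\mathcal G_{-\sigma}$, $0\le\sigma\le s$, are supported in a fixed compact set. Quantize them with compactly supported kernels. Since the metrics converge smoothly on compact sets, the commutator formula gives
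$$\tfrac d{d\sigma}\big\langle\operatorname{Op}_{h_n}(a\circ\mathcal G_{-\sigma})w_n(\sigma),w_n(\sigma)\big\rangle\to0$$
uniformly in $\sigma$. Hence any semiclassical measure of $w_n(s)$ dominates $(\mathcal G_s)_*\mu_0$. Its mass is at most $\|\psi\|_2^2$, so the two are equal. ∎

**Lemma 3.5.** *Let $Z=M$, $t_n/\lambda_n^2\to\infty$ and $t_n/(\lambda_nr(x_n))\to\infty$. Then for each compact $K$,*
$$\frac1{t_n}\int_0^{t_n}\|\nabla u_n(t)\|^2_{L^2(K)}\,dt\to0 .$$

*Proof.* By (2.3) and (3.2), the integrand is $O\big((1+\lambda_n^{-1})\|u_n\|_{L^2(K')}\big)$ for a larger compact set $K'$. By (H1) and (2.5),
$$\|u_n\|_{L^3_tL^2(K')}\lesssim\lambda_n,\qquad\|u_n\|_{L^4_tL^2(K')}\lesssim1.$$
This settles the case $t_n\to\infty$.

Suppose now that $t_n$ is bounded, so that $\lambda_n\to0$. Put $\ell_n=r(x_n)$ and pass to the subsequence of Lemma 3.4. Define a seminorm on $C_c^\infty(\mathbb R^3)$ by
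$$p(\psi)=\lim_{T\to\infty}\limsup_{n\to\infty}\ \sup_{T\lambda_n\ell_n\le t\le t_n}\lambda_n^{-1}\|e^{it\Delta}\iota_n\psi\|_{L^2(K')}.$$
Since $\lambda_n\ell_n=o(t_n)$, it suffices to show that $p=0$.

Choose $R$ so that $K'\subset\{r<R\}$, and so that $|\nabla r|=1$ and $\operatorname{Hess}r\ge0$ on $\{r\ge R\}$. Let $a(r)$ increase smoothly from $0$ for $r\le R$ to $1$ for $r\ge R+1$. Set $X=a\nabla r$ and $m_n(t)=m_X(u_n(t))$.

We have $\nabla X\ge0$, and $\Delta\operatorname{div}X$ is bounded. Lemma 2.4 therefore gives $m_n'\ge-C\lambda_n^2$. Since $t_n$ is bounded,
$$m_n(t)\ge m_n(T\lambda_n\ell_n)-C\lambda_n^2\qquad\text{for }T\lambda_n\ell_n\le t\le t_n .$$

By Lemma 3.4 and the boundedness of $h_n\nabla w_n$ in $L^2$,
$$\lambda_n^{-1}m_n(T\lambda_n\ell_n)\to\int q\circ\mathcal G_T\,d\mu_0 .$$
Here $|q|\le|\xi|$, and for large $r$ the symbol $q$ is the radial component of $\xi$.

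Almost every trajectory escapes. If $Z'$ is a rescaling of $M$ this is (H2), and on a cone it is automatic. Along an escaping unit-speed geodesic, (2.2) gives $(r^2/2)''\to1$, so $r'\to1$. Thus, as $T\to\infty$, the last integral tends to
$$\int|\xi|\,d\mu_0=\||\nabla|^{1/2}\psi\|_2^2.$$

On the other hand, $m_n\le\|au_n\|_2\|\nabla u_n\|_2$. For every $\kappa>0$ this implies
$$\|u_n\|^2_{L^2(K')}\le\|u_n\|_2^2-\|au_n\|_2^2\le\|u_n\|_2^2-2\kappa\lambda_nm_n+\kappa^2\lambda_n^2\|\nabla u_n\|_2^2 .$$
Dividing by $\lambda_n^2$ and taking limits, we obtain
$$p(\psi)\le\|(1-\kappa|\nabla|)\psi\|_2\qquad\text{for all }\kappa>0 .$$

Since $p(\psi)\le\|\psi\|_2$, the seminorm extends to $L^2$, and the inequality extends to $H^1$. If $\hat\psi$ is supported in $\nu\le|\xi|\le\nu+\delta$, the choice $\kappa=1/\nu$ gives $p(\psi)\le\delta\nu^{-1}\|\psi\|_2$.

Now let $\hat\psi$ be supported in a fixed annulus, and split it into $O(\delta^{-1})$ such shells. The triangle and Cauchy–Schwarz inequalities give $p(\psi)\lesssim\delta^{1/2}\|\psi\|_2$. Hence $p(\psi)=0$, and $p=0$ by density. ∎

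*Proof of Proposition 3.3.* Put $\ell_n=t_n/\lambda_n$, so that $\ell_n\gg\lambda_n$. It suffices to prove
$$\|u_n(t_n)\|_{L^2(B(y_n,\rho_n))}=o(\lambda_n)\qquad\text{for all }y_n\in Z\text{ and }\rho_n=o(\ell_n).\tag{3.3}$$
Indeed, the gradient bound follows from (3.3) and (2.3), after enlarging $\rho_n$ to be at least $\lambda_n$. In the norm $\|\cdot\|_*$, radii $\rho\ll\lambda_n$ and $\rho\gg\lambda_n$ are controlled by (3.2), and the remaining radii by (3.3).

**Scenario 1: $\ell_n\lesssim r(x_n)$.** Apply Lemma 3.4 with $s=1$. The density $|w_n(1)|^2$ converges, without loss of mass, to the image of $|\hat\psi|^2d\xi$ under $\xi\mapsto\exp_{x'}(2\xi)$.

A geodesic visits any given point at only countably many times. In polar coordinates, Fubini's theorem therefore shows that this image has no atoms. The rescaled balls have radius $\rho_n/\ell_n\to0$, so (3.3) follows.

**Scenario 2: $\ell_n/r(x_n)\to\infty$.** Let $X=r\nabla r$, $I(t)=\|ru_n(t)\|_2^2$ and $m(t)=m_X(u_n(t))$. Since $r=o(\ell_n)$ on the support of $u_n(0)$, we have $I(0)=o(t_n^2)$ and $I(t_n)\lesssim t_n^2$. By Lemma 2.4,
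$$I'=4m,\qquad m'=2\|\nabla u_n\|_2^2+\mathcal R.$$
On a cone $\mathcal R=0$. On $M$, (2.2) and Hölder's inequality give
$$|\mathcal R|\lesssim\int r^{-1}|\nabla u_n|^2+r^{-2}|u_n||\nabla u_n|\lesssim\|r^{-1/2}\nabla u_n\|_2 .$$
Thus $\int_0^{t_n}|\mathcal R|=o(t_n)$ by Lemma 3.5.

The quantity $I-4tm+4t^2\|\nabla u_n\|_2^2$ has derivative $-4t\mathcal R$, so it is $o(t_n^2)$ at time $t_n$. On a cone it equals $\|u_nX+2it\nabla u_n\|_2^2$. On $M$ the two differ by $O(\lambda_n^2)$, which is $o(t_n^2)$ because $\ell_n\to\infty$ there. Writing $f_n=u_n(t_n)/\lambda_n$ and $k_n=X/(2\ell_n)$, we conclude that
$$\|\lambda_n\nabla f_n-ik_nf_n\|_2\to0.\tag{3.4}$$

If $r(y_n)/\ell_n\to\infty$, then (3.3) follows from $I(t_n)\lesssim\lambda_n^2\ell_n^2$. So assume that $r(y_n)/(2\ell_n)\to\nu\in[0,\infty)$.

Choose $\rho_n'$ with $\rho_n+\lambda_n\ll\rho_n'\ll\ell_n$. Let $0\le\theta_n\le1$ equal $1$ on $B(y_n,\rho_n)$, vanish outside $B(y_n,\rho_n')$, and satisfy $|\nabla\theta_n|\lesssim1/\rho_n'$. Then $g_n=\theta_nf_n$ also satisfies (3.4). On its support, $|k_n|\to\nu$ and $\lambda_n\operatorname{div}k_n\to0$ uniformly.

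For a test function $\zeta$, use (3.4), integrate by parts, and use (3.4) again:
$$\lambda_n^2\langle\nabla g_n,\nabla\zeta\rangle=\nu^2\langle g_n,\zeta\rangle+o(1)\big(\|\zeta\|_2+\lambda_n\|\nabla\zeta\|_2\big).$$
With $H_n=-\lambda_n^2\Delta$, this says that $(1+H_n)^{-1/2}(H_n-\nu^2)g_n\to0$ in $L^2$.

Fix $\delta>0$, and let $\Pi_n$ be the spectral projection of $H_n$ onto $[\nu^2-\delta,\nu^2+\delta]$. Then $(1-\Pi_n)g_n\to0$, and hence
$$\|f_n\|^2_{L^2(B(y_n,\rho_n))}\le\langle f_n,g_n\rangle\lesssim\|\Pi_nf_n\|_2+o(1)=\lambda_n^{-1}\|\Pi_n\iota_n\psi\|_2+o(1).$$

By Lemma 3.2,
$$\lambda_n^{-2}\langle e^{-isH_n}\iota_n\psi,\iota_n\psi\rangle\to\langle e^{is\Delta}\psi,\psi\rangle\qquad\text{for each }s.$$
By Lévy's theorem, the spectral measures of $\lambda_n^{-1}\iota_n\psi$ for $H_n$ converge weakly to that of $\psi$ for $-\Delta$ on $Z_\infty$. The limit has no atoms, since $\Delta$ has no eigenvalues. Letting $n\to\infty$ and then $\delta\to0$ proves (3.3). ∎

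**Corollary 3.6.** *Let $\phi_n$ converge strongly in a frame, and let $w_n$ be bounded in $W(\mathbb R)$. With norms taken over $\{|t|>A\lambda_n^2\}$,*
$$\lim_{A\to\infty}\limsup_{n\to\infty}\Big(\|e^{it\Delta}\phi_n\|_{L^4_tL^\infty_x}+\big\||w_n|^4\nabla e^{it\Delta}\phi_n\big\|_{L^1_tL^2_x}\Big)=0 .$$

*Proof.* Let $\rho(t)=\lambda_n(|t|/\lambda_n^2)^{3/4}$. By Proposition 3.3, applied along subsequences,
$$\lim_{A\to\infty}\limsup_{n\to\infty}\sup_{|t|>A\lambda_n^2}\Big(\|e^{it\Delta}\phi_n\|_*+\sup_y\|\nabla e^{it\Delta}\phi_n\|_{L^2(B(y,\rho(t)))}\Big)=0.$$
Also $\int_{|t|>A\lambda_n^2}\rho^{-2}\,dt\lesssim A^{-1/2}$. Now apply Lemma 2.2. ∎

## 4. Construction of minimal blowup solutions

### 4.1. Decoupling

We first show that the weak limits of a nonlinear solution are determined by those of the linear solution with the same data.

**Lemma 4.1.** *In Lemma 3.2, suppose also that $-t_n/\lambda_n^2\to\tau\in[-\infty,\infty]$ and $e^{it_n\Delta}u_n(0)\rightharpoonup\phi$. Then $e^{-is\Delta}v(s)$ takes the value $\phi$ at $s=\tau$.*

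*Proof.* If $\tau$ is finite, $u_n(0)$ converges weakly both to $v(\tau)$ and to $e^{i\tau\Delta}\phi$.

Suppose $\tau=-\infty$; the other case is symmetric. For a test function $\psi$, the Duhamel formula gives
$$\begin{aligned}&\Big|\big\langle\nabla\big[e^{iA\lambda_n^2\Delta}u_n(t_n-A\lambda_n^2)-e^{it_n\Delta}u_n(0)\big],\nabla\iota_n\psi\big\rangle\Big|\\&\qquad\lesssim\|\nabla u_n\|_{L^\infty_tL^2_x}\int_{t<-A\lambda_n^2}\big\||u_n(t_n+t)|^4\nabla e^{it\Delta}\iota_n\psi\big\|_2\,dt .\end{aligned}$$
As $n\to\infty$, the left side tends to $|\langle\nabla(e^{iA\Delta}v(-A)-\phi),\nabla\psi\rangle|$. Let $A\to\infty$ and use Corollary 3.6. ∎

**Proposition 4.2.** *In a given frame, let $\phi_n$ converge strongly and let $w_n\rightharpoonup0$. Suppose that the solutions $v_n$ and $z_n$ with data $\phi_n$ and $w_n$ exist on compact intervals $J_n\ni0$, with $S_{J_n}(v_n)+S_{J_n}(z_n)\le K$. Then for large $n$, the solution $u_n$ with data $\phi_n+w_n$ exists on $J_n$ and $S_{J_n}(u_n)\le K+1$.*

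*Proof.* If not, we may pass to a subsequence and shrink $J_n$ so that $u_n$ exists on $J_n$ with $S_{J_n}(u_n)=K+1$. Extend all three solutions by the linear flow. Then $d_n=u_n-v_n-z_n$ is bounded in $W(\mathbb R)$.

We claim that $\sup_t\|d_n(t)\|_*\to0$. By (2.5) this gives $S_{J_n}(u_n)\le K+o(1)$, a contradiction.

If the claim fails, Lemma 3.1(ii) provides times $t_n$ and a second frame in which $d_n(t_n)$ has a nonzero weak limit. Pass to a subsequence so that, in the second frame,
$$e^{it_n\Delta}\phi_n\rightharpoonup\alpha,\qquad e^{it_n\Delta}w_n\rightharpoonup\beta.$$

One of $\alpha$ and $\beta$ vanishes. Indeed, suppose $\alpha\ne0$. Then $t_n/\lambda_n^2$ is bounded by Proposition 3.3, and we may assume it converges. In the first frame, $e^{it_n\Delta}\phi_n$ then converges strongly and $e^{it_n\Delta}w_n\rightharpoonup0$. So $\beta=0$ by Lemma 3.1(iv).

Let $u$, $v$ and $z$ be the limits given by Lemma 3.2 in the second frame. They solve the same equation (2.7). By Lemma 4.1, their data at a common point $\tau\in[-\infty,\infty]$ are $\alpha+\beta$, $\alpha$ and $\beta$.

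Lemma 2.3(iii) now shows that either $v=0$ and $u=z$, or $z=0$ and $u=v$. In both cases $d_n(t_n)\rightharpoonup0$, contrary to the choice of frame. ∎

### 4.2. Embedding nonlinear profiles

Let $\mathcal K\subset\dot H^1(Z_\infty)$ be compact and let $\eta>0$. Then there is $\delta>0$ such that
$$\limsup_{n\to\infty}S_{[-\delta\lambda_n^2,\delta\lambda_n^2]}(e^{it\Delta}f_n)<\eta\quad\text{whenever }f_n\to f\in\mathcal K\text{ strongly}.\tag{4.1}$$
To see this, approximate $\mathcal K$ by finitely many test functions. Then use (2.5) and the $L^\infty$ bound in (3.2).

**Proposition 4.3.** *Let $f_n\to\phi$ strongly in a frame. Suppose the solution $v$ on $Z_\infty$ with data $\phi$ exists on $[0,\infty)$ with finite $S$ norm. Then for large $n$ the solutions $u_n$ with data $f_n$ exist on $[0,\infty)$, with uniformly bounded $S$ norm. The same holds backward in time.*

*Proof.* Let $\eta$ be small relative to $E(\phi)$, as in Lemma 2.3(i). Let $v_+$ be the scattering state of $v$, and choose $\phi_n^+\to v_+$ strongly. By Corollary 3.6 and (2.5), we may fix $T$ such that
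$$\limsup_{n\to\infty}S_{[T\lambda_n^2,\infty)}(e^{it\Delta}\phi_n^+)+C\|\nabla(v(T)-e^{iT\Delta}v_+)\|_2<\eta,\tag{4.2}$$
where $C$ is the constant in the linear $S$ estimate.

Take $\delta$ from (4.1) for $\mathcal K=v([0,T])$, with $T/\delta$ an integer. For large $n$, the solution $u_n$ exists on $[0,\delta\lambda_n^2]$ with $S$ norm at most $2\eta$. Lemma 3.2 and uniqueness give $u_n(\delta\lambda_n^2)\rightharpoonup v(\delta)$. Since $E(u_n)\to E(\phi)=E(v(\delta))$, the convergence is strong by (3.1).

Repeating this step $T/\delta$ times bounds $S_{[0,T\lambda_n^2]}(u_n)$ and shows that $u_n(T\lambda_n^2)\to v(T)$ strongly. By (4.2), the forward linear evolution of $u_n(T\lambda_n^2)$ has $S$ norm less than $\eta$ for large $n$. Lemma 2.3(i) completes the proof. ∎

For Euclidean frames the hypothesis on $v$ always holds. Indeed, by [7], every finite-energy solution on $\mathbb R^3$ is global with finite $\dot H^1$ Strichartz norms, including $L^4_tL^\infty_x$.

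### 4.3. Existence of minimal blowup solutions

For $\tau\in(0,\infty]$, let $L(E,\tau)$ be the supremum of $S_J(u)$ over solutions of energy at most $E$ on compact intervals with $|J|\le\tau$. For small $E$, Lemma 2.3 gives $L(E,\infty)<\infty$.

**Lemma 4.4.** *Let $u_n$ be solutions on compact intervals $J_n\ni0$, with $\limsup E(u_n)\le E_c$ and $S_{J_n}(u_n)\to\infty$. Assume that $\limsup_nL(E,|J_n|)<\infty$ for every $E<E_c$. If $u_n(0)\rightharpoonup\phi\neq0$ in a frame, then the convergence is strong.*

*Proof.* Choose $\phi_n\to\phi$ strongly and set $w_n=u_n(0)-\phi_n$. Suppose $E(w_n)$ has a positive limit along a subsequence. By (3.1), both $\phi_n$ and $w_n$ then have limiting energy below $E_c$.

The corresponding solutions exist on $J_n$ with bounded $S$ norm, by the hypothesis and Lemma 2.3(ii). Proposition 4.2 then bounds $S_{J_n}(u_n)$, a contradiction. ∎

*Proof of Theorem 1.2(i).* It suffices to show that
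$$E_c=\sup\{E:\ L(E,\tau)<\infty\text{ for some }\tau>0\}$$
is infinite. If it is finite, there are solutions with $E(u_n)\le E_c+1/n$, $|J_n|\le1/n$ and $S_{J_n}(u_n)\to\infty$.

By (2.8) and a time translation, we may assume $0\in J_n$ and $\|u_n(0)\|_*\gtrsim1$. Lemmas 3.1(ii) and 4.4 give a frame in which a subsequence of $u_n(0)$ converges strongly.

If $\lambda_n\gtrsim1$ along a subsequence, then $|J_n|=o(\lambda_n^2)$. In that case (4.1) and Lemma 2.3(i) bound $S_{J_n}(u_n)$. Otherwise $\lambda_n\to0$, so the frame is Euclidean and Proposition 4.3 bounds $S_{J_n}(u_n)$. Both conclusions are contradictions. ∎

For the rest of the paper, set $E_c=\sup\{E:L(E,\infty)<\infty\}$. When $E_c<\infty$, call a sequence of solutions *critical* if $\limsup E(u_n)\le E_c$ and $u_n$ exists on $[a_n,b_n]\ni0$ with
$$S_{[a_n,0]}(u_n)\to\infty,\qquad S_{[0,b_n]}(u_n)\to\infty.$$
Critical sequences exist by the definition of $E_c$. We say that a maximal solution *blows up* in a time direction if its $S$ norm is infinite in that direction.

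**Proposition 4.5.** *For any critical sequence, a subsequence of $u_n(0)$ converges strongly in some frame. The limit generates a solution on $Z_\infty$ that blows up in both directions.*

*Proof.* By (2.8), there are $t_n\ge0$ with $S_{[0,t_n]}(u_n)\le1$ and $\|u_n(t_n)\|_*\gtrsim1$. By Lemmas 3.1(ii) and 4.4, a subsequence of $u_n(t_n)$ converges strongly to some $\phi$ in a frame. The maximal solution $v$ with data $\phi$ blows up in both directions, by Proposition 4.3.

Assume $-t_n/\lambda_n^2\to\tau\in[-\infty,0]$, and apply Lemma 3.2 with $J_n=[0,t_n]$. The limit has finite $S$ norm and agrees with $v$ between times $\tau$ and $0$. Since $v$ blows up backward, $\tau$ is finite and lies in the lifespan of $v$.

Thus $u_n(0)\rightharpoonup v(\tau)$. The energies converge, so the convergence is strong. ∎

Write $D_\lambda f(r,\theta)=\lambda^{1/2}f(\lambda r,\theta)$ for dilation on a cone.

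**Theorem 4.6.** *Suppose $E_c<\infty$. If $Z=M$, assume Theorem 1.1. Then there is a maximal solution $v$ on $I\times Z$, with $0<E(v)\le E_c$, that blows up in both directions and has the following compactness property.*

*(i) If $Z$ is a cone, then $\{D_{\lambda(t)}v(t):t\in I\}$ is precompact in $\dot H^1$ for some continuous $\lambda:I\to(0,\infty)$.*

*(ii) If $Z=M$, then $\{v(t):t\in I\}$ is precompact in $\dot H^1$.*

*Proof.* The frame in Proposition 4.5 cannot be Euclidean, by [7]. If $Z=M$, it cannot be conic either, by Theorem 1.1. Hence every critical sequence has a subsequence whose data converge in $\dot H^1(Z)$, after dilation if $Z$ is a cone. Let $v$ be the solution generated by one such limit.

For any $t_n\in I$, the sequence $v(t_n+\cdot)$ is critical. This proves (ii).

For (i), define $\Lambda(f)>0$ for $f\ne0$ by
$$\int\frac r{r+\Lambda(f)}|\nabla f|^2=\frac12\int|\nabla f|^2.$$
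The function $\Lambda$ is continuous and satisfies $\Lambda(D_\lambda f)=\Lambda(f)/\lambda$. So we may take $\lambda(t)=\Lambda(v(t))$. ∎

## 5. Preclusion of compact solutions

On cones we combine the virial and local mass arguments of [13, 14].

*Proof of Theorem 1.1.* We may assume that $Y$ is connected. By Lemma 2.3, it suffices to show $E_c=\infty$. Otherwise, take $v$ from Theorem 4.6(i), and let $\mathcal K$ be the closure of its normalized orbit. Every element of $\mathcal K$ has energy $E(v)>0$, and
$$\varepsilon(R):=\sup_{f\in\mathcal K}\big(\|\nabla f\|_{L^2(r>R)}+\|f\|_{L^6(r>R)}\big)\to0\quad\text{as }R\to\infty .$$

We will show that $S_J(v)\le C(\mathcal K)$ for every compact interval $J\subset I$, contradicting blowup. After rescaling $v$, we may assume that $\max_J\lambda=\lambda(t_0)=1$. The tails of $v(t)$ are then bounded by $\varepsilon(R)$ for all $t\in J$.

**Step 1: the length of $J$ is bounded.** For $X=r\partial_r$ we have
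$$V_X(f)=2\|\nabla f\|_2^2+2\|f\|_6^6\ge4E(f).$$
By Lemma 2.4, $\frac d{dt}m_{\chi_RX}(v)\ge E(v)$ on $J$ for some $R=R(\mathcal K)$. Since $|m_{\chi_RX}(v)|\lesssim R^2$, we get $|J|\le T_0(\mathcal K)$.

**Step 2: the scale is bounded below.** Let $\mathcal M_R(t)=\int\chi_R^2|v(t)|^2$. We have $v(t_0)\in\mathcal K$ and $0\notin\mathcal K$. By compactness, $\mathcal M_R(t_0)\ge c_0(\mathcal K)>0$ for all large $R$. Moreover,
$$|\mathcal M_R'|\lesssim R^{-1}\|v\|_{L^2(R<r<2R)}\|\nabla v\|_{L^2(r>R)}\lesssim\varepsilon(R).$$
By Step 1, we may fix $R=R(\mathcal K)$ so that $\mathcal M_R\ge c_0/2$ throughout $J$.

Splitting the integral at $r=A\lambda(t)$ and using Hölder's inequality gives
$$\mathcal M_R(t)\lesssim A^2\lambda(t)^2+R^2\varepsilon(A)^2.$$
Taking $A$ large shows that $\lambda(t)\ge\lambda_0(\mathcal K)>0$ on $J$.

**Step 3: conclusion.** The set $v(J)$ lies in the fixed compact set $\{D_{1/\lambda}f:f\in\mathcal K,\ \lambda_0\le\lambda\le1\}$. By (4.1) in a constant frame and Lemma 2.3(i), the $S$ norm of $v$ is at most $1$ on every subinterval of $J$ of some fixed length $\delta(\mathcal K)$. With Step 1, this bounds $S_J(v)$. ∎

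*Proof of Theorem 1.2(ii) and (iii).* If $L(E_0,\infty)=\infty$, then $E_c\le E_0$. Theorem 4.6(ii) gives a nonzero solution with precompact orbit and energy at most $E_0$. It is global by part (i).

Conversely, a scattering solution tends weakly to zero, by Proposition 3.3 in a constant frame. If its orbit is also precompact, its energy vanishes. This proves (ii).

For (iii), suppose $v$ has precompact orbit and $0<E(v)\le E_0$. The functional $V_X$ is continuous and positive on the closure of the orbit, so $V_X(v(t))\ge2\eta>0$ for all $t$. By (2.9) and compactness, for large $R$,
$$\tfrac d{dt}m_{\chi_RX}(v)\ge\eta\qquad\text{on }\mathbb R .$$
This contradicts $|m_{\chi_RX}(v)|\lesssim R^2$. Part (iii) now follows from (ii) and Lemma 2.3. ∎

*Proof of Corollary 1.3.* Let $A=f^2$ in (a) and $A=ab$ in (b). Set
$$X=\alpha(\rho)\partial_\rho,\qquad\alpha=\frac1A\int_0^\rho A .$$
This field is smooth and $\operatorname{div}X=1$. Its tangential covariant derivative is nonnegative, because the warping functions increase.

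Since $A'/A$ is nonincreasing and unbounded near $0$,
$$A(\rho)=\int_0^\rho\frac{A'}A\,A>\frac{A'(\rho)}{A(\rho)}\int_0^\rho A,$$
which says that $\alpha'>0$. Thus $\nabla X\ge0$, $X$ is a virial field, and $V_X(u)\ge\frac23\|u\|_6^6$. It remains to check (H1) and (H2), and to treat the perturbations in (a).

In (a), the eigenvalues of $\nabla X$ are positive and tend to $1/3$ as $\rho\to0$ or $\rho\to\infty$. Hence $\nabla X\ge cg$, and
$$V_X(u)\gtrsim\|\nabla u\|_2^2+\|u\|_6^6.$$
Both inequalities persist under the stated perturbations, by Hölder's and Sobolev's inequalities. The first makes $\langle X,\dot x\rangle$ grow at least linearly along each unit-speed geodesic. So the metric is nontrapping, and Lemma 2.1(ii) applies.

In (b), a unit-speed geodesic conserves $p_\theta=a^2\dot\theta$ and $p_z=b^2\dot z$. Where $\rho>0$, it satisfies
$$\dot\rho^2+\frac{p_\theta^2}{a^2}+\frac{p_z^2}{b^2}=1,\qquad\ddot\rho=\frac{p_\theta^2a'}{a^3}+\frac{p_z^2b'}{b^3}\ge0 .$$
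Thus $\rho$ is convex along the geodesic. Either $\rho\to\infty$, or $\rho$ converges and $\dot\rho\to0$. In the second case the equations force $\rho\to0$, $p_\theta=0$ and $|p_z|=1$. At each point these conditions define a null set of directions, so (H2) holds.

The only geodesic trapped in both directions is the circle $\rho=0$. The set $\{\rho<1\}$ is isometric to a convex subset of a hyperbolic cylinder $\mathbb H^3/\mathbb Z$, and the pressure of this closed orbit at $1/2$ is $-1$. Lemma 2.1(iii) gives (H1), and Theorem 1.2(iii) applies at every energy. ∎
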